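\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\curl}{curl}

\title[The Reach of an Adversary in Glauber Dynamics]{The Reach of an Adversary in Glauber Dynamics:\\ Stationary Measures of Three-Dimensional Ferromagnets Are Gibbs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An adversary who controls some vertices of a spin system can pin them, which imposes a boundary condition, or keep changing them, which drives the system out of equilibrium. Can the second kind of control be felt far away? At infinite distance this is the classical question of whether every stationary measure of the Glauber dynamics is a Gibbs measure. Holley and Stroock proved in 1977 that this holds in dimensions one and two. In higher dimensions the question has remained open even for the nearest-neighbor Ising ferromagnet.

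We prove it in dimension three, for all finite-range ferromagnets with bounded interactions, at every positive temperature and with no symmetry assumption. We also bound, in finite volume and polynomial time, how far a distant adversary can push the system from local equilibrium. The main tool is a comparison inequality for probability currents. It comes from a Hodge Laplacian on the hypercube whose heat kernel is nonnegative when the dynamics is monotone.
\end{abstract}

\maketitle

\section{Introduction}

Gibbs measures describe the equilibria of a spin system, and the Glauber dynamics~\cite{glauber} describes how the system moves. Detailed balance makes every Gibbs measure stationary for the dynamics. On a finite graph the converse is immediate. On an infinite graph it is not, because energy might enter from infinity and sustain a steady state that is out of equilibrium.

The \emph{corrupted Glauber dynamics} of Chin, Moitra, Mossel and Sandon~\cite{cmms} gives such outside influence a concrete form. An adversary sets the spins of a set $A$ of vertices, using any information about the past, and the other vertices update honestly. A \emph{static} adversary pins the spins of $A$. This is a boundary condition, and at low temperature it can select a phase. On the square grid it does so in polynomial time, by a recent theorem of Ganguly and Gheissari~\cite{gg}. A \emph{dynamic} adversary keeps changing the spins. One of the questions raised in~\cite{cmms} is what this extra freedom achieves, and it is shown there that on the complete graph it can hold the system between its two phases. See~\cite{cm,gm} for later work on influence and corruption in this setting.

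We study the question on lattices and other sparse graphs. Suppose the adversary controls \emph{everything} outside a large ball. Can it produce any local statistics at the center that boundary conditions cannot produce? For time-averaged statistics, the answer is no exactly when every stationary measure of the infinite-volume dynamics is Gibbs (Proposition~\ref{prop: equivalence}).

That problem has a long history. Holley~\cite{holley} showed that translation-invariant stationary measures on $\Z^d$ are Gibbs, and his free energy method was extended in~\cite{hs75,kunsch,jk19}. Holley and Stroock~\cite{hs77} removed translation invariance for $d\le2$, and Jahnel and K\"oppl~\cite{jk25} recently extended their theorem to periodic orbits in the same dimensions. The case $d\ge3$ is Problem IV.7.1 in Liggett's book~\cite{liggett}, and he listed it again among the open problems in~\cite{liggett12}. As van Enter, Fern\'andez and Sokal point out~\cite{efs}, it is unresolved even for the nearest-neighbor Ising model. For that model monotonicity gives the answer when the Gibbs measure is unique, so the difficulty lies in the coexistence regime. There translation invariance is a real restriction, since the interface states of Dobrushin~\cite{dobrushin} on $\Z^3$ are stationary and break it.

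\subsection{Our Contributions}
We solve the problem for ferromagnets in three dimensions, and we prove finite-volume versions that hold against every adversary.

For context, the Holley--Stroock method bounds the rate at which free energy is dissipated in a ball of radius $r$ by $O(r^{d-2})$. For $d\le2$ the method forces the dissipation to vanish. For $d=3$ it allows the dissipation to grow linearly in $r$, and it does not stop this energy from being focused on the origin.

We show that a ferromagnet cannot focus it. The probability current at the origin is at most a weighted sum of the absolute values of the currents at any earlier time. The weights are the influences of the earlier spins on the spins near the origin. The squared influences, summed over all of space and the whole past, are bounded by a variance and so are at most $1$. By Cauchy--Schwarz, a current of size $\delta$ at the origin uses up about $\delta^2r/r^{d-2}$ of this total during the times that lie between $r$ and $2r$ in the past. When $d=3$ every dyadic scale costs about $\delta^2$, and there are infinitely many scales. Hence $\delta=0$.

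\subsection{Main Results}
We call a Glauber dynamics \emph{ferromagnetic} if its rates are local, bounded away from zero and infinity, reversible and attractive (Definition~\ref{def: rates}). This includes the heat-bath and Metropolis dynamics of every finite-range Ising model with bounded nonnegative couplings and bounded fields. The couplings and fields may vary from site to site.

\begin{theorem}\label{thm: intro stationary}
For the Ising model on $\Z^3$ at any inverse temperature $0\le\beta<\infty$, a probability measure is stationary for the Glauber dynamics if and only if it is a Gibbs measure. The same holds for every finite-range ferromagnetic Glauber dynamics on $\Z^3$.

Moreover, from any initial configuration, the law at time $t$ approaches the set of Gibbs measures as $t\to\infty$ along a set of times of density one.
\end{theorem}

See Theorem~\ref{thm: stationary}, which covers every bounded-degree graph whose balls $B_r$ around some vertex $o$ satisfy $\sum_r r^2/|B_r|=\infty$. In particular it covers random-bond ferromagnets and bounded random fields on $\Z^3$, for every realization of the disorder. After the spins of one sublattice are reversed, it also covers the nearest-neighbor antiferromagnet in any field.

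To state the finite-volume results we need to measure the distance from local equilibrium.

\begin{definition}[Gibbs Defect]\label{def: defect}
Let $\nu\gamma_\ell$ be the law obtained from $\nu$ by resampling the spins in $B_\ell$ from their conditional Gibbs distribution. The \emph{Gibbs defect} $D_\ell(\nu)$ is the total variation distance between the marginals of $\nu$ and $\nu\gamma_\ell$ on $B_{\ell+1}$.
\end{definition}

A small defect means that a static adversary could reproduce the law on $B_{\ell+1}$. It would pin the outer sphere to a random pattern and wait for equilibrium. In the next two theorems $\tilde\mu_t$ is the law of the corrupted dynamics at time $t$, and the initial state and the adversary's strategy are arbitrary.

\begin{theorem}\label{thm: intro lattice}
Consider a ferromagnetic Glauber dynamics on a subgraph of $\Z^3$, and suppose no corrupted vertex is within distance $R\ge2$ of $o$. Then for every time interval $I\subset[R,\infty)$ of length at least $R^2$,
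\[ \frac1{|I|}\int_I D_\ell(\tilde\mu_t)\,dt\le\frac{C}{\sqrt{\log R}}. \]
On subgraphs of $\Z^2$ the bound is $C/\sqrt R$.
\end{theorem}

On a general graph we can replace the growth condition by a limit on the number of corrupted vertices.

\begin{theorem}\label{thm: intro budget}
Consider a ferromagnetic Glauber dynamics on an $n$-vertex graph of bounded degree. If at most $m$ vertices are corrupted, where $m\ge1$, and none is within distance $R$ of $o$, then the average of $D_\ell(\tilde\mu_t)$ over any interval $I\subset[R,\infty)$ of length at least $n$ is at most $C\sqrt{m/R}$.
\end{theorem}

Thus keeping a neighborhood at distance $R$ out of equilibrium takes $\Omega(R)$ corrupted vertices, on every such graph and at every fixed temperature. Both results are formalized in Theorem~\ref{thm: distance}.

The new ingredient is Theorem~\ref{thm: current}, which holds on every finite graph. It is modeled on the Helffer--Sj\"ostrand representation for continuous spins~\cite{helffer}, in which the gradient of a ferromagnetic diffusion evolves by a symmetric, positivity-preserving semigroup. Passing from positivity to an inequality for absolute values is the familiar argument behind Kato's inequality~\cite{hsu}. For discrete systems, gradient intertwinings are known for birth-death chains~\cite{cj}, and weighted sums over squares in configuration space appear in the Bochner identity of~\cite{bcdp}. Our observation is that attractiveness is precisely the condition under which the squares can be weighted so that the Hodge Laplacian has nonpositive off-diagonal entries.

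\subsection{Future Questions}
We do not settle Theorem~\ref{thm: intro stationary} for $d\ge4$. Our proof allows an influence to travel a distance of order $s$ in time $s$. The count above suggests that replacing this by $\sqrt s$ would reach $d=4$, but we have no such estimate out of equilibrium.

Can the exceptional set of times in Theorem~\ref{thm: intro stationary} be removed for the nearest-neighbor model? Is the linear budget in Theorem~\ref{thm: intro budget} the right one? Finally, our results concern local equilibrium, and they leave open the conjecture of~\cite{cmms} on maintaining global polarization in expanders.

\section{Preliminaries}
Let $G=(V,E)$ be a connected graph, finite or countable, with degrees at most $\Delta\ge2$. Let $\Omega=\{-1,+1\}^V$, ordered coordinatewise, and let $\sigma^x$ be $\sigma$ with the spin at $x$ flipped. Fix $o\in V$, and let $B_r$ and $S_r$ be the ball and the sphere of radius $r$ around $o$. For $\Lambda\subset V$, let $\partial\Lambda$ be the set of vertices of $\Lambda$ with a neighbor outside $\Lambda$. Note that $\partial B_r\subset S_r$ and $|S_r|\le\Delta^r$.

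\begin{definition}[Ferromagnetic Rates]\label{def: rates}
Fix $\kappa>0$. Flip rates $c_x:\Omega\to[\kappa,1]$, $x\in V$, are \emph{ferromagnetic} if the following hold.
\begin{enumerate}
\item \emph{Locality.} The rate $c_x$ depends only on the spins at $x$ and its neighbors.
\item \emph{Reversibility.} For every finite $\Lambda$ and every configuration $\xi$ outside $\Lambda$, there is a probability measure $\mu^{\Lambda,\xi}$ on $\{-1,+1\}^\Lambda$ such that $\mu^{\Lambda,\xi}(\sigma)c_x(\sigma\xi)=\mu^{\Lambda,\xi}(\sigma^x)c_x(\sigma^x\xi)$ for all $\sigma$ and all $x\in\Lambda$.
\item \emph{Attractiveness.} Let $\sigma\le\tau$. If $\sigma(x)=\tau(x)=-1$ then $c_x(\sigma)\le c_x(\tau)$. If $\sigma(x)=\tau(x)=+1$ then $c_x(\sigma)\ge c_x(\tau)$.
\end{enumerate}
A \emph{Gibbs measure} is a probability measure on $\Omega$ whose conditional law on each finite $\Lambda$, given the configuration $\xi$ outside $\Lambda$, is $\mu^{\Lambda,\xi}$.
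\end{definition}

The main example is the heat-bath dynamics of the Ising model,
\[ c_x(\sigma)=\Big[1+\exp\Big(2\beta\sigma(x)\Big(h_x+\sum_{y\sim x}J_{xy}\sigma(y)\Big)\Big)\Big]^{-1}, \]
with bounded $J_{xy}=J_{yx}\ge0$ and bounded $h_x$. The upper bound $c_x\le1$ only fixes the unit of time. A finite-range model on $\Z^d$ fits the definition once we join all pairs of sites within the range, and then $|B_r|=O(r^d)$.

Detailed balance determines $\mu^{\Lambda,\xi}$. So this measure depends on $\xi$ only through the neighbors of $\Lambda$, and its conditional laws on subsets are again of the same form. Some configuration has mass at least $2^{-|\Lambda|}$, and one flip changes the mass by a factor of at least $\kappa$. Therefore
\begin{equation}\label{eq: lower}
\mu^{\Lambda,\xi}(\sigma)\ge(\kappa/2)^{|\Lambda|}\qquad\text{for all }\sigma.
\end{equation}

Write $\|\nu-\nu'\|_\Lambda$ for the total variation distance between the marginals on $\Lambda$. Since $\gamma_\ell$ acts as a Markov kernel on the spins in $B_{\ell+1}$,
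\begin{equation}\label{eq: lipschitz}
|D_\ell(\nu)-D_\ell(\nu')|\le2\|\nu-\nu'\|_{B_{\ell+1}}.
\end{equation}
A measure $\nu$ is Gibbs if and only if $D_\ell(\nu)=0$ for all $\ell$. Indeed, if $D_\ell(\nu)=0$ and $\Lambda\subset B_\ell$, then the conditional law on $\Lambda$ given the spins in $B_{\ell+1}\setminus\Lambda$ is the Gibbs one, and we can let $\ell\to\infty$.

We use the continuous-time version of the model of~\cite{cmms}. On a graph with $n$ vertices, one unit of time corresponds to about $n$ single-site steps.

\begin{definition}[Corrupted Glauber Dynamics]
Let $A\subset V$. The vertices outside $A$ carry independent rate-one Poisson clocks whose rings have independent uniform marks in $[0,1]$. Let $(\F_t)$ be a filtration to which the marked clocks are adapted, and such that the marked clocks after time $t$ are independent of $\F_t$. An \emph{$A$-corrupted Glauber dynamics} is any adapted $\Omega$-valued process $(\tilde X_t)_{t\ge0}$, right-continuous with left limits, with the following property. A spin $x\notin A$ changes only when its clock rings, and at a ring at time $t$ it flips if and only if the mark is at most $c_x(\tilde X_{t-})$.
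\end{definition}

Nothing else is assumed about the spins in $A$ or about $\tilde X_0$. The case $A=\emptyset$ is the usual Glauber dynamics.

For finite $\Lambda$ we regard $\{-1,+1\}^\Lambda$ as a hypercube. From now on the letter $e$ denotes an edge of this hypercube. Its endpoints $e^-\le e^+$ differ at one vertex $x(e)\in\Lambda$, called its \emph{direction}. For a function $u$ on the hypercube, put $\nabla u(e)=u(e^+)-u(e^-)$.

\begin{definition}[Current and Dissipation]
Let $\Lambda$ be finite and disjoint from $A$, and let $t>0$. The fluxes out of the two ends of an edge are
\[ \phi_t^\pm(e)=\E\big[c_{x(e)}(\tilde X_t)\,\one\{\tilde X_t|_\Lambda=e^\pm\}\big]. \]
The \emph{current} is $j_t=\phi^-_t-\phi^+_t$ and the \emph{activity} is $a_t=\phi_t^-+\phi_t^+$. The \emph{dissipation} at $x$ and in $\Lambda$ are
\[ g_x^\Lambda(t)=\sum_{e:\,x(e)=x}\frac{j_t(e)^2}{a_t(e)},\qquad g^\Lambda(t)=\sum_{x\in\Lambda}g_x^\Lambda(t). \]
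\end{definition}

A ring with mark at most $\kappa$ always causes a flip. So every configuration on $\Lambda$ has positive probability at every time $t>0$, and $a_t>0$. Since $\sum_{x(e)=x}a_t(e)=\E c_x(\tilde X_t)\le1$, Cauchy--Schwarz gives
\begin{equation}\label{eq: g}
\sum_{x(e)=x}|j_t(e)|\le\sqrt{g_x^\Lambda(t)}\le1,\qquad\text{and}\qquad g_x^\Lambda(t)\le g_x^{\Lambda'}(t)\quad\text{for }x\in\Lambda\subset\Lambda'.
\end{equation}
The last inequality, for finite $\Lambda'$ disjoint from $A$, holds because each flux for $\Lambda$ is a sum of fluxes for $\Lambda'$.

If $u$ depends only on the spins in $\Lambda$, put $\tilde Lu(\eta)=\sum_{x\in\Lambda}c_x(\eta)(u(\eta^x)-u(\eta))$ for $\eta\in\Omega$. Whatever the adversary does, $t\mapsto\E u(\tilde X_t)$ is Lipschitz, and for almost every $t$,
\begin{equation}\label{eq: forward}
\frac{d}{dt}\E u(\tilde X_t)=\E\tilde Lu(\tilde X_t)=\sum_e j_t(e)\nabla u(e).
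\end{equation}

\subsection*{Notation}
We write $\tilde\mu_t$ for the law of $\tilde X_t$ and $\tilde\mu^\Lambda_t$ for its marginal on $\Lambda$. We write $c_x^\Lambda$, $L^\Lambda$, $P_t^\Lambda$ and $\mu^\Lambda$ for the rates, generator, semigroup and reversible measure of the uncorrupted dynamics in $\Lambda$ with all other spins frozen at $+1$. By locality,
\begin{equation}\label{eq: interior}
\phi_t^\pm(e)=\tilde\mu_t^\Lambda(e^\pm)\,c^\Lambda_{x(e)}(e^\pm)\qquad\text{if }x(e)\notin\partial\Lambda.
\end{equation}
If $x(e)\in\partial\Lambda$, the ratio of the two sides lies in $[\kappa,1/\kappa]$. For a time interval $I$, we write $\bar g_x^\Lambda(I)$ and $\bar g^\Lambda(I)$ for the averages over $t\in I$. Constants $C$ depend only on $\Delta$, $\kappa$ and $\ell$, and may change from line to line.

\section{Tracing Currents Back in Time}
In this section there is no adversary. Fix a finite set $\Lambda$ and drop it from the notation. The conductance of an edge with direction $x$ is
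\[ q(e)=\mu(e^-)c_x(e^-)=\mu(e^+)c_x(e^+), \]
and for functions on edges we put $\langle\omega,\omega'\rangle=\sum_eq(e)\omega(e)\omega'(e)$. If a law has density $F$ with respect to $\mu$, then its current is $-q\nabla F$, and its density after time $t$ is $P_tF$. The following theorem therefore compares the absolute values of the currents at two different times.

\begin{theorem}\label{thm: current}
For every function $F$, every increasing function $f$ and every $t\ge0$,
\[ \big\langle|\nabla P_tF|,\nabla f\big\rangle\le\big\langle|\nabla F|,\nabla P_tf\big\rangle. \]
\end{theorem}

Without the absolute values this would be an identity, by reversibility. The difficulty is that $|\nabla F|$ is not a gradient. We will extend the map $\nabla F\mapsto\nabla P_tF$ to all functions on edges, in a way that is both symmetric and positive.

A \emph{square} of the hypercube is given by two vertices $x\ne y$ and a configuration $\sigma$ with $\sigma(x)=\sigma(y)=-1$. Its corners are $\sigma,\sigma^x,\sigma^y,\sigma^{xy}$, and its sides are
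\[ e_1=(\sigma,\sigma^x),\quad e_2=(\sigma^x,\sigma^{xy}),\quad e_3=(\sigma,\sigma^y),\quad e_4=(\sigma^y,\sigma^{xy}). \]
Give a corner $\tau$ the weight
\[ w(\tau)=\mu(\tau)c_x(\tau)c_y(\tau)=\frac{q(e)q(e')}{\mu(\tau)}, \]
where $e,e'$ are the two sides that meet at $\tau$. The next lemma is the only place in the paper where attractiveness is used.

\begin{lemma}\label{lemma: corners}
In every square, $\max\{w(\sigma),w(\sigma^{xy})\}\le\min\{w(\sigma^x),w(\sigma^y)\}$.
\end{lemma}

\begin{proof}
The spin at $y$ is $-1$ in both $\sigma\le\sigma^x$, and the spin at $x$ is $+1$ in both $\sigma^x\le\sigma^{xy}$. Hence
\begin{align*}
w(\sigma)&=q(e_1)c_y(\sigma)\le q(e_1)c_y(\sigma^x)=w(\sigma^x),\\
w(\sigma^{xy})&=q(e_2)c_x(\sigma^{xy})\le q(e_2)c_x(\sigma^x)=w(\sigma^x).
\end{align*}
Exchanging $x$ and $y$ gives the other two inequalities.
\end{proof}

\begin{lemma}\label{lemma: hodge}
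There are linear operators $Q_t$, $t\ge0$, on functions of edges such that $Q_t$ is self-adjoint for $\langle\cdot,\cdot\rangle$, has nonnegative entries, and satisfies $Q_t\nabla u=\nabla P_tu$ for all $u$.
\end{lemma}

\begin{proof}
Let $\nabla^*$ be the adjoint of $\nabla$ with respect to $\langle\cdot,\cdot\rangle$ and the inner product of $L^2(\mu)$. Explicitly,
\begin{equation}\label{eq: adjoint}
\nabla^*\one_e=\frac{q(e)}{\mu(e^+)}\one_{e^+}-\frac{q(e)}{\mu(e^-)}\one_{e^-},\qquad\text{and}\qquad L=-\nabla^*\nabla.
\end{equation}
For each square $\square$ set
\[ \curl_\square\omega=\omega(e_1)+\omega(e_2)-\omega(e_3)-\omega(e_4),\qquad W_\square=\max\{w(\sigma),w(\sigma^{xy})\}. \]
Define a self-adjoint operator $\mathcal H$ by
\begin{equation}\label{eq: hodge}
\langle\omega,\mathcal H\omega'\rangle=\sum_\tau\mu(\tau)\,\nabla^*\omega(\tau)\,\nabla^*\omega'(\tau)+\sum_\square W_\square\,\curl_\square\omega\,\curl_\square\omega',
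\end{equation}
and let $Q_t=\exp(-t\mathcal H)$. The curl of a gradient vanishes, so $\mathcal H\nabla u=\nabla\nabla^*\nabla u=-\nabla Lu$. It follows that $Q_t\nabla u=\nabla P_tu$.

It remains to show that $\langle\one_e,\mathcal H\one_{e'}\rangle\le0$ for $e\ne e'$, since a matrix with nonnegative off-diagonal entries has a nonnegative exponential. Two distinct edges lie in at most one square, and edges with a common endpoint do lie in one. So if $e$ and $e'$ are not sides of a square, both sums in \eqref{eq: hodge} vanish. Otherwise \eqref{eq: adjoint} gives the following values.
\[
\begin{array}{c|c|c}
\{e,e'\}&\text{first sum}&\text{second sum}\\ \hline
\{e_1,e_3\}&w(\sigma)&-W_\square\\
\{e_2,e_4\}&w(\sigma^{xy})&-W_\square\\
\{e_1,e_2\}&-w(\sigma^x)&W_\square\\
\{e_3,e_4\}&-w(\sigma^y)&W_\square\\
\{e_1,e_4\}\text{ or }\{e_2,e_3\}&0&-W_\square
\end{array}
\]
By the choice of $W_\square$ and Lemma~\ref{lemma: corners}, the total in each row is at most $0$.
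\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: current}]
By Lemma~\ref{lemma: hodge}, $|\nabla P_tF|=|Q_t\nabla F|\le Q_t|\nabla F|$ on every edge. Since $\nabla f\ge0$,
\[ \langle|\nabla P_tF|,\nabla f\rangle\le\langle Q_t|\nabla F|,\nabla f\rangle=\langle|\nabla F|,Q_t\nabla f\rangle=\langle|\nabla F|,\nabla P_tf\rangle.\qedhere \]
\end{proof}

\section{The Adversary's Energy Budget}
We next bound the dissipation that an adversary can sustain. The argument is that of Holley and Stroock~\cite{hs77}, averaged over time as in~\cite{jk25}. We give the proof because we need a quantitative form that holds in the presence of corruptions.

\begin{prop}\label{prop: budget}
Let $I\subset(0,\infty)$ be a compact interval of positive length.
\begin{enumerate}
\item If $r\ge1$ and $A\cap B_{2r}=\emptyset$, then $\bar g^{B_r}(I)\le C|B_{2r}|\,(r^{-2}+|I|^{-1})$.
\item If $|V|=n<\infty$ and $A\cap B_r=\emptyset$, then $\bar g^{B_r}(I)\le C(|A|+n/|I|)$.
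\end{enumerate}
\end{prop}

Both bounds come from the following balance, which says that free energy enters a region only through its boundary.

\begin{lemma}\label{lemma: balance}
Let $C_0=\log(2/\kappa)$. For every finite $\Lambda$ disjoint from $A$,
\[ \bar g^\Lambda(I)\le C_0\frac{|\Lambda|}{|I|}+C_0\sum_{x\in\partial\Lambda}\sqrt{\bar g_x^\Lambda(I)}. \]
\end{lemma}

\begin{proof}
Let $F_t=\tilde\mu_t^\Lambda/\mu^\Lambda$, and let $H(t)=\sum_\sigma\tilde\mu^\Lambda_t(\sigma)\log F_t(\sigma)$ be the relative entropy. By \eqref{eq: lower}, $0\le H(t)\le C_0|\Lambda|$. The function $H$ is Lipschitz on $I$, and by \eqref{eq: forward} we have $H'(t)=\sum_ej_t(e)\nabla\log F_t(e)$ for almost every $t$. For an edge with direction $x$, detailed balance gives
\[ \nabla\log F_t(e)=\log\frac{\tilde\mu^\Lambda_t(e^+)c^\Lambda_x(e^+)}{\tilde\mu^\Lambda_t(e^-)c^\Lambda_x(e^-)}. \]
By \eqref{eq: interior}, this equals $-\log(\phi_t^-(e)/\phi_t^+(e))$ if $x\notin\partial\Lambda$, and it differs from that value by at most $2C_0$ if $x\in\partial\Lambda$. We use the inequality $(a-b)\log(a/b)\ge2(a-b)^2/(a+b)$ for $a,b>0$, together with \eqref{eq: g}, to obtain
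\[ H'(t)\le-2g^\Lambda(t)+2C_0\sum_{x\in\partial\Lambda}\sqrt{g^\Lambda_x(t)}. \]
Average over $I$ and use the concavity of the square root.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: budget}]
For (2), apply Lemma~\ref{lemma: balance} to $\Lambda=V\setminus A$. Here $|\partial\Lambda|\le\Delta|A|$, while $\bar g_x^\Lambda(I)\le1$ and $\bar g^{B_r}(I)\le\bar g^\Lambda(I)$ by \eqref{eq: g}.

For (1), put $b_k=\bar g^{B_k}(I)$ for $k\le2r$. By \eqref{eq: g}, we have $\sum_{x\in S_k}\bar g_x^{B_k}(I)\le b_k-b_{k-1}$, and in particular $b_k$ is nondecreasing. Lemma~\ref{lemma: balance} and Cauchy--Schwarz give
\[ b_k\le C_0\frac{|B_k|}{|I|}+C_0\sqrt{|S_k|(b_k-b_{k-1})}. \]
If $b_r\le2C_0|B_{2r}|/|I|$ we are done. Otherwise, for every $r<k\le2r$ the first term on the right is less than $b_k/2$. Then $0<b_k^2\le4C_0^2|S_k|(b_k-b_{k-1})$, and so
\[ \frac1{b_{k-1}}-\frac1{b_k}\ge\frac{b_k-b_{k-1}}{b_k^2}\ge\frac1{4C_0^2|S_k|}. \]
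Summing over $k$ and applying Cauchy--Schwarz once more yields $1/b_r\ge r^2/(4C_0^2|B_{2r}|)$.
\end{proof}

\section{No Dynamic Effect at a Distance}
We now combine the last two sections. Fix an integer $\ell\ge0$, and for a time interval $I$ write
\[ \bar D(I)=\frac1{|I|}\int_ID_\ell(\tilde\mu_t)\,dt. \]

\begin{theorem}\label{thm: distance}
Consider an $A$-corrupted Glauber dynamics with ferromagnetic rates. Let $R\ge1$ be an integer with $A\cap B_R=\emptyset$, and let $I\subset[R,\infty)$ be a compact interval.
\begin{enumerate}
\item If $|I|\ge R^2$, then $\displaystyle\bar D(I)\le C\Big(\sum_{k=1}^R\frac{k^2}{|B_k|}\Big)^{-1/2}$.
\item If $|V|=n\le|I|$ and $\max\{|A|,1\}\le m$, then $\bar D(I)\le C\sqrt{m/R}$.
\end{enumerate}
\end{theorem}

Part (1) gives Theorem~\ref{thm: intro lattice}, and part (2) is Theorem~\ref{thm: intro budget}. The proof compares the corrupted dynamics, over a time of order $r$, with the uncorrupted dynamics in $B_r$. It does so at every dyadic scale $r$.

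Let $r_0$ be the least power of two that is at least $2\ell+2$, and let $\mathcal R$ be the set of powers of two in $[r_0,R/2]$. Put
\[ \theta=\frac1{24\Delta^3},\qquad\varepsilon_r=|B_{\ell+1}|(2\Delta)^{-r},\qquad\text{so that}\qquad(1+|S_r|)\,\varepsilon_r\le C2^{-r}. \]
We abbreviate the superscript $B_r$ to $r$, as in $P^r_s$, $L^r$ and $\mu^r$. Our test function is the fraction of plus spins in $B_\ell$, and we will follow its evolution:
\[ f(\sigma)=\frac{|\{x\in B_\ell:\sigma(x)=+1\}|}{|B_\ell|},\qquad f_s^r=P_s^rf. \]
Both take values in $[0,1]$. The first lemma is the standard bound on the speed of propagation.

\begin{lemma}\label{lemma: speed}
Let $r\in\mathcal R$, $0\le s\le\theta r$ and $t\ge R$. Let $u$ be a $[0,1]$-valued function of the spins in $B_{\ell+1}$. Then almost surely
\[ \big|\E[u(\tilde X_t)\mid\F_{t-s}]-P^r_su(\tilde X_{t-s})\big|\le\varepsilon_r. \]
Moreover, $|\nabla P_s^ru(e)|\le\varepsilon_r$ whenever $x(e)\in S_r$.
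\end{lemma}

\begin{proof}
Both claims compare two processes that initially agree on $B_{r-1}$. Run them for time $s$ with the same clocks and marks in $B_r$. The first disagreement at a vertex of $B_{r-1}$ can appear only when its clock rings and some neighbor already disagrees. Let $k=r-\ell-1\ge r/2$. Tracing first disagreements backwards, we see that a disagreement in $B_{\ell+1}$ requires a self-avoiding path of $k$ vertices of $B_{r-1}$, ending in $B_{\ell+1}$, whose clocks ring in order. This event depends only on the clocks. As $s\le2\theta k$, its probability is at most
\[ |B_{\ell+1}|\frac{(\Delta s)^k}{k!}\le|B_{\ell+1}|(6\Delta\theta)^k=|B_{\ell+1}|(2\Delta)^{-2k}\le\varepsilon_r.\qedhere \]
\end{proof}

Next we bound the defect by the currents in $B_\ell$.

\begin{lemma}\label{lemma: defect}
Let $r\ge\ell+1$, and let $\pi$ be a law on $\{-1,+1\}^{B_r}$ with density $F$ with respect to $\mu^r$. Then $D_\ell(\pi)\le C\langle|\nabla F|,\nabla f\rangle$.
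\end{lemma}

\begin{proof}
Partition the hypercube into subcubes $K$ according to the spins outside $B_\ell$. On $K$, the density of $\pi\gamma_\ell$ is the $\mu^r$-average of $F$ over $K$. This differs from $F$ by at most $\sum_{e\subset K}|\nabla F(e)|$. Hence
\[ D_\ell(\pi)\le\sum_K\mu^r(K)\sum_{e\subset K}|\nabla F(e)|. \]
For $e\subset K$ we have $q(e)\ge\kappa(\kappa/2)^{|B_\ell|}\mu^r(K)$ by \eqref{eq: lower}, and $\nabla f(e)=1/|B_\ell|$.
\end{proof}

The total squared influence of the spins at time $t-s$ on the value of $f$ at time $t$ is measured by
\[ \Gamma_r(t,s)=\sum_ea_{t-s}(e)\big(\nabla f_s^r(e)\big)^2, \]
where the activity is that of the corrupted dynamics in $\Lambda=B_r$. The next lemma is where Theorem~\ref{thm: current} enters.

\begin{lemma}\label{lemma: one scale}
For $r\in\mathcal R$, $0\le s\le\theta r$ and $t\ge R$,
\[ D_\ell(\tilde\mu_t)\le C\sqrt{g^{B_r}(t-s)\,\Gamma_r(t,s)}+C2^{-r}. \]
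\end{lemma}

\begin{proof}
Let $\pi=\tilde\mu^{B_r}_{t-s}$ and $F=\pi/\mu^r$. By reversibility, $\pi P_s^r$ has density $P_s^rF$. By Lemma~\ref{lemma: speed}, $\|\tilde\mu_t-\pi P_s^r\|_{B_{\ell+1}}\le\varepsilon_r$. We apply \eqref{eq: lipschitz}, Lemma~\ref{lemma: defect} and Theorem~\ref{thm: current}, in this order:
\[ D_\ell(\tilde\mu_t)-2\varepsilon_r\le D_\ell(\pi P_s^r)\le C\langle|\nabla P_s^rF|,\nabla f\rangle\le C\langle|\nabla F|,\nabla f_s^r\rangle. \]
For an edge with direction $x$,
\[ q(e)\nabla F(e)=\pi(e^+)c_x^r(e^+)-\pi(e^-)c_x^r(e^-). \]
If $x\in S_r$, the absolute values of these quantities sum to at most $1$ over the edges with direction $x$, and $|\nabla f_s^r(e)|\le\varepsilon_r$ by Lemma~\ref{lemma: speed}. If $x\notin S_r$, then $q(e)\nabla F(e)=-j_{t-s}(e)$ by \eqref{eq: interior}. Therefore
\[ \langle|\nabla F|,\nabla f_s^r\rangle\le\sum_e|j_{t-s}(e)|\,|\nabla f_s^r(e)|+|S_r|\varepsilon_r. \]
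Cauchy--Schwarz with the weights $a_{t-s}(e)$ finishes the proof.
\end{proof}

The last lemma says that all scales draw on a single bounded variance. In three dimensions a bound for each scale separately would not be enough.

\begin{lemma}\label{lemma: variance}
For every $t\ge R$,
\[ \sum_{r\in\mathcal R}\int_{\theta r/2}^{\theta r}\Gamma_r(t,s)\,ds\le C. \]
\end{lemma}

\begin{proof}
For $r\in\mathcal R$ and $0\le s\le\theta r$, put
\[ \Phi_r(s)=\E\big[f_s^r(\tilde X_{t-s})^2\big],\qquad\Psi(s)=\E\big[\E[f(\tilde X_t)\mid\F_{t-s}]^2\big]. \]
The function $\Psi$ takes values in $[0,1]$ and does not depend on $r$. By Lemma~\ref{lemma: speed}, $|\Phi_r(s)-\Psi(s)|\le2\varepsilon_r$.

The function $\Phi_r$ is Lipschitz. We differentiate it using \eqref{eq: forward}, the equation $\partial_sf_s^r=L^rf_s^r$, and the identity
\[ \tilde L(u^2)(\eta)=2u(\eta)\tilde Lu(\eta)+\sum_{x\in B_r}c_x(\eta)\big(u(\eta^x)-u(\eta)\big)^2. \]
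For almost every $s$ this gives
\[ \Phi_r'(s)=-\Gamma_r(t,s)+2\,\E\Big[\big(f_s^r\cdot(L^r-\tilde L)f_s^r\big)(\tilde X_{t-s})\Big]. \]
The rates of $L^r$ and $\tilde L$ differ only at vertices of $S_r$, and there by at most $1$. So $|(L^r-\tilde L)f_s^r|\le|S_r|\varepsilon_r$ by Lemma~\ref{lemma: speed}. Integrating, we obtain
\[ \int_{\theta r/2}^{\theta r}\Gamma_r(t,s)\,ds\le\Psi(\theta r/2)-\Psi(\theta r)+Cr2^{-r}. \]
The elements of $\mathcal R$ are consecutive powers of two, so the terms involving $\Psi$ telescope.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: distance}]
Suppose that numbers $M_r\ge r^{-2}$ satisfy $\bar g^{B_r}(I-s)\le M_r$ for all $r\in\mathcal R$ and $0\le s\le\theta r$. We claim that
\begin{equation}\label{eq: master}
\bar D(I)^2\sum_{r\in\mathcal R}\frac r{M_r}\le C.
\end{equation}
Let $\bar\Gamma_r(s)$ be the average of $\Gamma_r(t,s)$ over $t\in I$. Averaging Lemma~\ref{lemma: one scale} over $t\in I$ and applying Cauchy--Schwarz gives $\bar D(I)\le C(M_r\bar\Gamma_r(s))^{1/2}+C2^{-r}$. Hence
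\[ \frac{\bar D(I)^2}{M_r}\le C\bar\Gamma_r(s)+Cr^24^{-r}. \]
Integrate this over $s\in[\theta r/2,\theta r]$ and sum over $r\in\mathcal R$. By Lemma~\ref{lemma: variance}, averaged over $t\in I$, the right side is bounded. This proves \eqref{eq: master}.

For (1), Proposition~\ref{prop: budget}(1) allows us to take $M_r=C|B_{2r}|/r^2$, because $2r\le R$ and $|I|\ge r^2$. The intervals $[2r,4r)$, $r\in\mathcal R$, cover $[2r_0,R]$, and
\[ \sum_{2r\le k<4r}\frac{k^2}{|B_k|}\le\frac{32r^3}{|B_{2r}|}\le\frac{Cr}{M_r}. \]
The terms with $k<2r_0$ add up to at most $C$, and $\bar D(I)\le1$. So \eqref{eq: master} gives $\bar D(I)^2\sum_{k\le R}k^2/|B_k|\le C$.

For (2), Proposition~\ref{prop: budget}(2) allows us to take $M_r=Cm$. If $R\ge2r_0$, then $\mathcal R$ contains an element larger than $R/4$, and \eqref{eq: master} gives the claim. If $R<2r_0$, the claim follows from $\bar D(I)\le1$.
\end{proof}

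\section{Stationary Measures}
To conclude, we let the distance to the adversary tend to infinity. In this section $G$ is infinite and $\mathcal G$ denotes the set of Gibbs measures. We use two standard facts from~\cite[Chapters I and IV]{liggett}. Every Gibbs measure is reversible, and hence stationary, for the Glauber dynamics. A measure $\nu$ is stationary if and only if $\nu(\tilde Lu)=0$ for all functions $u$ of finitely many spins.

\begin{theorem}\label{thm: stationary}
Suppose that the rates are ferromagnetic and that $\sum_{r\ge1}r^2/|B_r|=\infty$.
\begin{enumerate}
\item A probability measure is stationary for the Glauber dynamics if and only if it is a Gibbs measure.
\item For every $\ell$ and $\epsilon>0$ there is an $R$ with the following property. For every $A$-corrupted dynamics with $A\cap B_R=\emptyset$, and every compact interval $I\subset[R,\infty)$ with $|I|\ge R^2$, we have
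\[ \inf_{\nu\in\mathcal G}\|\tilde\mu_t-\nu\|_{B_\ell}<\epsilon \]
for all $t\in I$ outside a set of measure at most $\epsilon|I|$.
\item Let $\mu_t$ be the law of the uncorrupted dynamics, started from any initial law. There is a set of times of density one along which every weak limit point of $\mu_t$ is a Gibbs measure.
\end{enumerate}
\end{theorem}

The growth condition holds for every finite-range model on $\Z^3$, so this proves Theorem~\ref{thm: intro stationary}.

\begin{proof}
For (1), let $\nu$ be stationary and run the dynamics from $\nu$ with $A=\emptyset$. Then $\tilde\mu_t=\nu$ for all $t$. Theorem~\ref{thm: distance}(1) with $I=[R,R+R^2]$ gives
\[ D_\ell(\nu)\le C\Big(\sum_{r=1}^R\frac{r^2}{|B_r|}\Big)^{-1/2} \]
for every $R$. Thus $D_\ell(\nu)=0$ for every $\ell$, and $\nu$ is Gibbs.

For (2), we first show that there is a $k$ such that every $\pi$ with $D_k(\pi)\le1/k$ satisfies $\inf_{\nu\in\mathcal G}\|\pi-\nu\|_{B_\ell}<\epsilon$. If not, choose a counterexample $\pi_k$ for each $k$, and let $\nu$ be a weak limit point of this sequence. For $i\le k$ we have $D_i(\pi_k\gamma_k)=0$, so \eqref{eq: lipschitz} gives $D_i(\pi_k)\le2D_k(\pi_k)\le2/k$. Hence $D_i(\nu)=0$ for all $i$, and $\nu\in\mathcal G$. This contradicts the choice of the $\pi_k$. Now use Theorem~\ref{thm: distance}(1) to choose $R$ so that the average of $D_k(\tilde\mu_t)$ over $I$ is at most $\epsilon/k$, and apply Markov's inequality.

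For (3), the metric $\rho(\nu,\nu')=\sum_{\ell\ge1}2^{-\ell}\|\nu-\nu'\|_{B_\ell}$ induces weak convergence, and $\mathcal G$ is closed. Part (2) with $A=\emptyset$ and $I=[R,T]$ shows that $\frac1T\int_0^T\rho(\mu_t,\mathcal G)\,dt\to0$ as $T\to\infty$. A bounded nonnegative function whose averages tend to zero converges to zero along a set of density one.
\end{proof}

\begin{remark}
Inequality \eqref{eq: master} also gives a criterion with no growth condition. On any bounded-degree graph, and in particular on $\Z^d$ for every $d$, a stationary measure of a ferromagnetic dynamics is Gibbs as soon as its dissipation satisfies $g^{B_r}=O(r)$. To see this, take $M_r$ to be a constant multiple of $r$ and let $R\to\infty$.
\end{remark}

We end with the equivalence mentioned in the introduction, which holds for any growth rate and does not use attractiveness.

\begin{prop}\label{prop: equivalence}
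For a corrupted dynamics, let $\bar\mu_T=\frac1T\int_0^T\tilde\mu_t\,dt$. The following are equivalent.
\begin{enumerate}
\item Every stationary measure is Gibbs.
\item For every $\ell$, we have $D_\ell(\bar\mu_T)\to0$ as $R,T\to\infty$, uniformly over all $A$-corrupted dynamics with $A\cap B_R=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
If (2) holds, apply it to the uncorrupted dynamics started from a stationary measure to get (1).

Conversely, assume (1). Take any sequence of corrupted dynamics with $R,T\to\infty$, and pass to a subsequence along which $\bar\mu_T$ converges weakly to some $\nu$. Let $u$ depend on finitely many spins. Once these spins lie in $B_R$, equation \eqref{eq: forward} gives $|\bar\mu_T(\tilde Lu)|\le2\|u\|_\infty/T$. So $\nu$ is stationary, and hence Gibbs. By \eqref{eq: lipschitz}, $D_\ell(\bar\mu_T)\to D_\ell(\nu)=0$ along the subsequence. Since the sequence was arbitrary, (2) follows.
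\end{proof}

\end{document}
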